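\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^1}
\newcommand{\se}{\mathrm{SE}(2)}
\newcommand{\eps}{\epsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\title{Regularity of perimeter minimizers\\ in three-dimensional sub-Riemannian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A set minimizes the perimeter when no compactly supported change lowers the area of its boundary. The boundaries of such sets are the equilibria of least area of the mean curvature flow. In Euclidean space their theory rests on three results: the theorem of De Giorgi \cite{DG} that a minimizing boundary is smooth wherever its normal is close to a constant in the mean, the classification of entire minimizers in low dimension (see \cite{Si}), and the estimate of the singular set by Federer \cite{Fe}.

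In this paper the ambient space is a three-dimensional manifold with a smooth contact distribution $\mathcal D$ and a smooth metric on $\mathcal D$. Locally $\mathcal D$ has an orthonormal frame $X_1,X_2$ and is the kernel of a form $\Theta$ with $\Theta([X_1,X_2])=1$. The volume is $|\Theta\wedge d\Theta|$. The first example is the Heisenberg group $\HH=\R^2\times\R$, with the law
\[
(x,z)(x',z')=\big(x+x',\,z+z'+\tfrac12\langle Jx,x'\rangle\big),\qquad J(x_1,x_2)=(-x_2,x_1),
\]
the dilations $\delta_r(x,z)=(rx,r^2z)$ and the frame
\[
Y_1=\partial_{x_1}-\tfrac12x_2\partial_z,\qquad Y_2=\partial_{x_2}+\tfrac12x_1\partial_z .
\]
The second is the group $\se=\R^2\times S^1$ of rigid motions, with $X_1=\cos\theta\,\partial_{x_1}+\sin\theta\,\partial_{x_2}$ and $X_2=\partial_\theta$.

These two groups model the primary visual cortex \cite{PT,CS}. In the model of Citti and Sarti \cite{CS} a damaged image is lifted to a surface and moved by horizontal mean curvature. The completed image is expected to be a surface of least area, ruled by integral curves of constant combinations of $X_1$ and $X_2$. The flow has been studied, among others, in \cite{CC,BC,BFF,CNP}. In particular Baspinar and Citti \cite{BC} approach its uniqueness by seeking to realize every weak solution as a limit of Riemannian ones. We apply the same principle to the surfaces which the flow is meant to produce, and ask whether they are surfaces at all, and whether they are ruled.

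The obstacle is that in dimension three the minimal surface equation contains only one direction of differentiation, so that it is not even hypoelliptic. Minimizers need not be $C^1$, and their horizontal normal can jump \cite{Pa,CHY1,MSV,Ri}. The ruling is known under a priori assumptions: for $C^2$ surfaces \cite{CHMY}, for $C^1$ surfaces \cite{CHY2,GR1}, and for intrinsic graphs which are Lipschitz in the Euclidean sense \cite{CCM,BaC,NS}. The Bernstein theorems in $\HH$ also assume either regularity \cite{CHMY,BSV,RR,DGNP,HRR,GR2,NS} or the ruling itself \cite{Yo}. For an arbitrary minimizer one has density estimates and the approximation in measure by an intrinsic Lipschitz graph due to Monti \cite{Mo}, while the height estimate of \cite{MV2} is restricted to dimension at least five. Chen, Kao and Lien \cite{CKL1,CKL2} recently identified the isoperimetric sets of the Heisenberg groups without any regularity assumption. To our knowledge, however, it was not known that the boundary of a local minimizer is a topological surface near even one of its points.

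Here we establish the analogues of the three Euclidean results, with no a priori assumption.

The perimeter of a measurable set $E$ in an open set $\Omega$ is
\[
P(E;\Omega)=\sup\Big\{\int_E\dv W:\ W\text{ smooth and horizontal},\ \spt W\Subset\Omega,\ |W|\le1\Big\}.
\]
If it is locally finite, it defines a measure $\mu=P(E;\cdot)$, and $\int_E\dv W=\int\langle W,\nu\rangle\,d\mu$ for a horizontal unit field $\nu$, the outer normal. We write $\partial E$ for the support of $\mu$. The reduced boundary $\partial^*E$ consists of the points where the averages of $\nu$ on small balls converge to a unit vector, which is then taken as the value of $\nu$. The set $E$ is a \emph{minimizer} in $\Omega$ if $P(E;\Omega')\le P(F;\Omega')$ whenever $E\Delta F\Subset\Omega'\Subset\Omega$.

We call a horizontal curve \emph{straight} if it is a geodesic of the Tanaka--Webster connection; the explicit equation is in Section \ref{sec:prel}. In $\HH$ and in $\se$ the straight curves are exactly the integral curves of constant combinations of the two fields of the frame. Hausdorff dimension refers to the Carnot--Carath\'eodory distance, for which a smooth surface has dimension $3$.

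\begin{theorem}\label{thm:main}
Let $E$ be a minimizer in an open subset of a three-dimensional contact sub-Riemannian manifold. Then in that open set:
\begin{itemize}
\item[(i)] outside a closed set of Hausdorff dimension at most $1$, $\partial E$ is locally an intrinsic Lipschitz graph;
\item[(ii)] $\nu$ is continuous on $\partial^*E$, and $\partial E\setminus\partial^*E$ has Hausdorff dimension at most $1$;
\item[(iii)] $E$ has locally finite Euclidean perimeter;
\item[(iv)] $\mu$-almost every point is interior to an arc of a straight curve which lies in $\partial E$ and is orthogonal to $\nu$ at each of its points in $\partial^*E$.
\end{itemize}
\end{theorem}

The second result solves the Bernstein problem in $\HH$ among all sets of locally finite perimeter. Let $\mathcal R$ be the class of concave, non-affine functions $\rho:\R^2\to\R$ with $|D\rho|=1$ almost everywhere. For $\rho\in\mathcal R$ define $a_\rho$ and, up to a constant, $f_\rho$ by
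\begin{equation}\label{eq:af}
\int_{\R^2}\phi\,a_\rho\,dx=\int_{\R^2}\int_0^\infty\phi\big(x-sD\rho(x)\big)\,ds\,dx\quad(\phi\in C_c(\R^2)),\qquad
Df_\rho=J\big(\tfrac12x+a_\rho D\rho\big).
\end{equation}
We will see that $f_\rho$ exists and is locally Lipschitz.

\begin{theorem}\label{thm:bernstein}
Up to null sets, the minimizers in the whole of $\HH$ are exactly the empty set, $\HH$, the vertical half-spaces, and the sets $\{z<f_\rho(x)\}$ and $\{z>f_\rho(x)\}$ with $\rho\in\mathcal R$.
\end{theorem}

Two members of this family, both known \cite{RR,CHY1,MSV,Ri}, show that (i) and (ii) are sharp. For $\rho=-|x_2|$ the graph is $z=x_1x_2/2$. Its normal takes opposite values on the two sides of a horizontal line, and it is not an intrinsic Lipschitz graph near that line. For $\rho=x_1\cos\gamma-|x_2|\sin\gamma$ the normal jumps by the angle $2\gamma$, which can be arbitrarily small. So a theorem of De Giorgi type cannot yield a continuous normal in a whole ball. What it yields is a uniform bound on the oscillation of the normal (Theorem \ref{thm:eps}).

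The proof starts from the fact that every minimizer is a limit of smooth stable surfaces for the Riemannian approximations of the metric. Contact deformations have uniformly bounded second variation on these surfaces. We take the absolute value of their normal speed and fill in its zero set. This gives a uniform estimate on the derivatives of the vertical component of the normal. In the limit it implies (iii) and (iv), and it shows that the rulings shorter than $L$ carry perimeter at most $CL^4$. A ball of radius $L$ carries perimeter comparable to $L^3$, and this gain of one power replaces elliptic regularity.

Several ingredients have precedents. Selecting a given minimizer by a penalization is in the spirit of \cite{CL}, and Riemannian approximation has been used for the isoperimetric problem in \cite{CKL3}. Contact deformations of sets of finite perimeter appear in \cite{MoN}. A $BV$ bound is obtained from stability and translations in \cite{CSV}, for nonlocal perimeters. Lemma \ref{lem:cone} quantifies the cone property of \cite{MV1}, and $a_\rho$ is a transport density in the sense of \cite{EG}.

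Section \ref{sec:prel} fixes the notation and constructs the approximation. Section \ref{sec:asym} contains the uniform estimates. Theorem \ref{thm:bernstein} is proved in Section \ref{sec:entire}, and Theorem \ref{thm:main} in Section \ref{sec:reg}.

\section{Definitions and preliminary results}\label{sec:prel}

\subsection{Definition of normalized minimizers and straight curves}

By Darboux's theorem there are local coordinates in which $\Theta=dz-\frac12\langle Jx,dx\rangle$. The volume is then the Lebesgue measure, and
\[
X_i=A_{i1}Y_1+A_{i2}Y_2,\qquad \det A=1,
\]
for a smooth matrix $A$. Left translations, dilations, and the automorphisms $(x,z)\mapsto(Bx,z)$ with $\det B=1$ send a minimizer for one such matrix to a minimizer for another. The last of these maps reduce any constant $A$ to the identity. We denote by $d$ and $B(p,r)$ the Carnot--Carath\'eodory distance and balls of $\HH$, and we put $B_r=B(0,r)$. Near any point, after these changes of variables, a minimizer is of the following type.

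\begin{definition}
A normalized minimizer is a minimizer in $B_8$ for a smooth matrix $A$ such that $A-I$ and its derivatives up to order three have norm at most $1/10$ in $B_8$.
\end{definition}

The letters $c,C$ denote positive constants which are independent of $E$ and $A$. We identify $\nu$ with its components in the frame $X_1,X_2$. The perimeter measure and the normal for the frame $Y_1,Y_2$ are denoted by $\mu^0$ and $\nu^0$, so that $\nu\,\mu=A\nu^0\mu^0$.

Put $X_3=\partial_z$. Then $[X_1,X_2]=X_3+c_1X_1+c_2X_2$ for some functions $c_i$, and $[X_3,X_i]$ is horizontal. Define
\[
JX_1=X_2,\quad JX_2=-X_1,\quad JX_3=0,\qquad \omega(X_1)=-c_1,\quad\omega(X_2)=-c_2,\quad \omega(X_3)=0 .
\]
With $n_\vartheta=\cos\vartheta\,X_1+\sin\vartheta\,X_2$, consider on $B_8\times S^1$ the vector field
\[
\X=Jn_\vartheta-\omega(Jn_\vartheta)\,\partial_\vartheta
\]
and its flow $\Gamma_s$. The straight curves are the projections of its orbits. Let $\m$ be the image of $\mu$ under $p\mapsto(p,\vartheta(p))$, where $\nu(p)=n_{\vartheta(p)}$. Since $A^{T}JA=J$, the straight curve issuing from $(p,\vartheta(p))$ has direction $J\nu^0(p)$ in the frame $Y_1,Y_2$.

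An \emph{intrinsic Lipschitz graph} \cite{FSS3} is, up to a rotation, a set $S=\{(0,y,z)(u(y,z),0,0)\}$ with the following property: there is an open dilation invariant set $\mathcal C$, containing the positive $x_1$ half-axis, such that $p\,\mathcal C\cap S=\emptyset$ for all $p\in S$. On a manifold the notion is understood in the coordinates above.

\subsection{Compactness and approximation results}

We use freely the compactness theorem, the coarea formula and the approximation by smooth functions and sets for the horizontal variation \cite{FSS1,GN}. We also need the following known facts.

\begin{theorem}\label{thm:known}
Consider continuous matrices with $|A-I|\le1/10$.
\begin{itemize}
\item[(a)] If $E$ is a minimizer in $B(p,4r)$ and $p\in\partial E$, then $|B(p,r)\cap E|\ge cr^4$, $|B(p,r)\setminus E|\ge cr^4$ and $cr^3\le\mu^0(B(p,r))\le Cr^3$.
\item[(b)] Let $E_k$ be minimizers for matrices $A_k$ which converge to $A$ locally uniformly. A subsequence converges in $L^1_{loc}$ to a minimizer $E$ for $A$. Limits of points of $\partial E_k$ belong to $\partial E$, and $\int\phi(p,\nu^0_k)\,d\mu^0_k\to\int\phi(p,\nu^0)\,d\mu^0$ for every continuous $\phi$ with compact support.
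\item[(c)] A set of locally finite, nonzero perimeter in $\HH$ with constant $\nu^0$ is a vertical half-space.
\item[(d)] If $\nu^0$ is almost everywhere within an angle $\pi/4$ of a fixed vector in a neighborhood of $p\in\partial E$, then $\partial E$ is an intrinsic Lipschitz graph near $p$.
\end{itemize}
\end{theorem}

Part (a) holds for quasiminimizers \cite{KKLS}. Part (b) follows from (a), the usual cut-and-paste argument \cite[Chapter 21]{Ma} and Reshetnyak's continuity theorem. Part (c) is in \cite{FSS2}, and (d) is in \cite{MV1}.

For $0<\eps<1$ let $g_\eps$ be the Riemannian metric with orthonormal frame $X_1,X_2$ and $T=\eps X_3$. Define $P_\eps$ like $P$, but allowing all vector fields of $g_\eps$-norm at most $1$. Then $P_\eps\ge P$, and $P_\eps$ is $\eps$ times the perimeter of $g_\eps$. The Plateau problem in $\HH$ can have many solutions \cite{Yo}, so a penalization is needed to approximate a prescribed one.

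\begin{lemma}\label{lem:approx}
Let $E$ be a normalized minimizer. There are numbers $\eps_j\to0$, functions $h_j\in C_c^\infty(B_6)$ with $h_j\to0$ in $C^2$, and minimizers $E_j$ in $B_6$ of
\[
\mathcal F_j(F)=P_{\eps_j}(F)-\int_Fh_j
\]
such that $E_j\to E$ in $L^1(B_6)$ and $\Sigma_j=\partial E_j\cap B_6$ is a smooth surface. Let $\mu_j=P_{\eps_j}(E_j;\cdot)$, and let $N$ be the outer unit normal of $\Sigma_j$ in the frame $X_1,X_2,T$. Then $\mu_j(B_6)\le C$ and
\begin{equation}\label{eq:resh}
\int\phi(p,N)\,d\mu_j\to\int\phi\big(p,(\nu,0)\big)\,d\mu\qquad\text{for all }\phi\in C_c(B_6\times S^2).
\end{equation}
\end{lemma}

\begin{proof}
Fix a ball $\Omega$ with $B_6\Subset\Omega\Subset B_7$ and $\mu(\partial\Omega)=0$. All sets below are restricted to $\Omega$. Given $j$, take $g\in C_c^\infty(B_6)$ within $1/j$ of $2\cdot\one_E-1$ in $L^1(B_6)$. Put $h_j=\delta g$, with $0<\delta\le1$ so small that $\|h_j\|_{C^2}\le1/j$. By compactness, lower semicontinuity and the minimality of $E$, there is $k\ge1$ such that
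\[
P(F;\Omega)+k\,|(F\Delta E)\setminus B_6|\ge P(E;\Omega)-\delta/j\qquad\text{for every }F.
\]
Let $E_j$ minimize $P_\eps(F;\Omega)+2k|(F\Delta E)\setminus B_6|-\int_Fh_j$ among all $F$. The set $E$ is a limit of smooth sets with converging perimeters, and $P_\eps\to P$ on each smooth set. Hence, if $\eps=\eps_j<1/j$ is small enough, the minimum is at most $P(E;\Omega)-\int_Eh_j+\delta/j$. The two bounds give
\[
k\,|(E_j\Delta E)\setminus B_6|+\delta\int(\one_E-\one_{E_j})g\le2\delta/j .
\]
The integral is at least $|(E_j\Delta E)\cap B_6|-1/j$, so $|E_j\Delta E|\le3/j$. Moreover $P_{\eps_j}(E_j;\Omega)\le P(E;\Omega)+o(1)$. The vector measures $N\mu_j$ converge weakly to $(\nu,0)\mu$, so Reshetnyak's theorem gives \eqref{eq:resh}. Smoothness is the classical regularity of Riemannian minimizers in dimension three \cite{Ma}.
\end{proof}

\section{Asymptotic behavior of the approximating surfaces}\label{sec:asym}

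For $L>0$ consider the open set
\[
\mathcal O_L=\big\{y\in B_1\times S^1:\ \Gamma_{s_-}y\notin\spt\m\ \text{ and }\ \Gamma_{s_+}y\notin\spt\m\ \text{ for some }-L<s_-<0<s_+<L\big\}.
\]
A point of $\spt\m$ which lies over $B_1$ and not in $\mathcal O_L$ is an endpoint of an orbit arc of length $L$ contained in $\spt\m$. The aim of this section is the following.

\begin{theorem}\label{thm:rulings}
Let $E$ be a normalized minimizer. Then $\partial_z\one_E$ is a measure of mass at most $C$ in $B_3$, the distribution $\X\m$ is a measure in $B_2\times S^1$, and
\[
\m(\mathcal O_L)\le CL^4\qquad\text{for }0<L\le c .
\]
\end{theorem}

\subsection{Uniform estimates}

We work on $\Sigma_j$, write $\eps=\eps_j$, and integrate with respect to $\mu_j$ unless another measure is shown. The symbol $\nabla$ denotes the gradient on $\Sigma_j$ for $g_\eps$. Put
\[
t=\langle\partial_z,N\rangle_{g_\eps}=N_3/\eps,\qquad U=JN=N_1X_2-N_2X_1 .
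\]
The field $U$ is tangent to $\Sigma_j$, $|U|\le1$, and $\partial_z\one_{E_j}=-t\mu_j$. Where $\eps|t|<1$ we write $N=\cos\varphi\,n_\vartheta+\sin\varphi\,T$, with $\sin\varphi=\eps t$ and $\cos\varphi>0$. There a function $\phi(p,\vartheta)$ is regarded as a function on $\Sigma_j$.

The second fundamental form $\II$ of $\Sigma_j$ has trace $h_j$. The second derivative of $\mathcal F_j$ along the flow of a compactly supported field with normal component $u$ is
\[
Q(u)=\int\big(|\nabla u|^2-Vu^2\big),\qquad V=|\II|^2+\operatorname{Ric}(N,N)+Nh_j .
\]
By minimality $Q(u)\ge0$ for every Lipschitz $u$ with compact support.

\begin{lemma}\label{lem:structure}
For every Lipschitz $\psi$ with compact support in $\Sigma_j$,
\begin{equation}\label{eq:div}
\int U\psi=\int t\,\psi .
\end{equation}
Let $\mathcal E_j=|h_j|+\eps(1+t^2+|\nabla t|)$. On $\{\eps|t|\le1/2\}$ we have, for every smooth $\phi(p,\vartheta)$,
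\begin{gather}
|\nabla\phi-(\X\phi)U|+|U\phi-\X\phi|\le C_\phi\,\mathcal E_j,\label{eq:chain}\\
V\ge-\frac{2\,Ut}{1-\eps^2t^2}-C .\label{eq:V}
\end{gather}
\end{lemma}

\begin{proof}
Since $\det A=1$, for a smooth $\psi$ the field $(X_2\psi)X_1-(X_1\psi)X_2$ equals $(Y_2\psi)Y_1-(Y_1\psi)Y_2$. Its divergence is $\partial_z\psi$ and its normal component is $U\psi$. Integration over $E_j$ gives \eqref{eq:div}.

For fields $W,W'$ with constant components in the frame $X_1,X_2,T$ we have
\[
[W,W']=\eps^{-1}\langle JW,W'\rangle T+\omega(W)JW'-\omega(W')JW+O(\eps).
\]
Koszul's formula then gives the Levi-Civita connection:
\[
\bar\nabla_WW'=\frac1{2\eps}K_WW'+\omega(W)JW'+O(\eps),\qquad
K_WW'=\langle JW,W'\rangle T-\langle W,T\rangle JW'-\langle W',T\rangle JW .
\]
The errors are $O(\eps)$ together with their derivatives along the frame. In the curvature tensor the terms of order $\eps^{-2}$ are those of the Heisenberg group. The terms of order $\eps^{-1}$ cancel, because $[J,K_W]=K_{JW}$ and $\omega(T)=0$. Hence
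\[
\operatorname{Ric}(N,N)=-\frac1{2\eps^2}+t^2+O(1).
\]
In the tangent frame $e_1=-\sin\varphi\,n_\vartheta+\cos\varphi\,T$, $e_2=Jn_\vartheta$, the entries $\II_{ik}=\langle\bar\nabla_{e_i}N,e_k\rangle$ are, up to $O(\eps)$,
\begin{align*}
\II_{11}&=e_1\varphi, & \II_{12}&=\cos\varphi\,\big(e_1\vartheta+\omega(e_1)\big)-\frac1{2\eps}+\eps t^2,\\
\II_{21}&=e_2\varphi-\frac1{2\eps}, & \II_{22}&=\cos\varphi\,\big(e_2\vartheta+\omega(e_2)\big).
\end{align*}
Here $\nabla\varphi=\eps\nabla t/\cos\varphi$, $U=\cos\varphi\,e_2$ and $\omega(e_1)=O(\eps|t|)$. The relations $\II_{12}=\II_{21}$ and $\II_{11}+\II_{22}=h_j$ give
\[
|e_1\vartheta|+|e_2\vartheta+\omega(e_2)|\le C\mathcal E_j .
\]
The Euclidean length of $e_1$ is at most $C\eps(1+|t|)$, so \eqref{eq:chain} follows. Finally
$|\II|^2\ge2\,\II_{21}^2\ge\frac1{2\eps^2}-\frac2\eps\,e_2\varphi-C$, which gives \eqref{eq:V}.
\end{proof}

The next lemma is the key estimate of the paper.

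\begin{lemma}\label{lem:key}
There is a universal constant $\Lambda$ with the following property. Let $\chi$ have compact support in $B_5$, be Lipschitz on $\Sigma_j\cap\{\eps|t|\le3/4\}$, and satisfy $0\le\chi\le1/(2\eps)$. Then
\begin{equation}\label{eq:key}
\int_{\{|t|<\chi\}}|\nabla t|^2\le\Lambda+\int_{\{|t|<\chi\}}\Big[|\nabla\chi|^2+\Big(\frac{2\,Ut}{1-\eps^2t^2}+C\Big)(\chi^2-t^2)\Big].
\end{equation}
In particular
\begin{equation}\label{eq:key2}
\int_{\{|t|<\chi\}}|\nabla t|^2\le2\Lambda+C\int_{\{|t|<\chi\}}\big(|\nabla\chi|^2+\chi^2+\chi^4\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\zeta\in C_c^\infty(B_6)$ equal to $1$ on $B_5$, and let $\Psi_s$ be the flow of
\begin{equation}\label{eq:contact}
Z=\zeta\,\partial_z+(Y_2\zeta)Y_1-(Y_1\zeta)Y_2 .
\end{equation}
The brackets $[Z,Y_i]$ are horizontal, so $\Psi_s$ preserves $\mathcal D$. By a change of variables
\begin{equation}\label{eq:change}
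P_\eps(\Psi_sE_j;B_6)=\int|\det D\Psi_s|\,|M_sN|\,d\mu_j ,
\end{equation}
where the rows of $M_s$ are the components of $\Psi_s^*X_1,\Psi_s^*X_2,\Psi_s^*T$ in the frame $X_1,X_2,T$. The first two of these fields are horizontal, so no entry of $M_s$ contains a negative power of $\eps$. Thus $M_0=I$, and the derivatives of $M_s$ in $s$ up to order two are bounded independently of $\eps$. Since $\mu_j(B_6)\le C$ and $\|h_j\|_{C^2}\le1$, the normal component $v$ of $Z$ satisfies $Q(v)\le\Lambda$.

On $B_5$ we have $v=t$. Since $Q(|v|)=Q(v)$, the function $u=\max(|v|,\chi)$ satisfies
\[
0\le Q(u)=Q(v)+\int_{\{|t|<\chi\}}\big[|\nabla\chi|^2-|\nabla t|^2-V(\chi^2-t^2)\big].
\]
Now \eqref{eq:V} gives \eqref{eq:key}, and Young's inequality gives \eqref{eq:key2}.
\end{proof}

The region where $t$ is very large can be cut off at no cost.

\begin{lemma}\label{lem:cutoff}
We have $\int_{B_3}|t|\le C$. Moreover there are Lipschitz functions $\eta_j:\Sigma_j\to[0,1]$, equal to $1$ on $\{|t|\le\eps_j^{-1/8}\}$ and to $0$ on $\{|t|\ge2\eps_j^{-1/4}\}$, such that
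\begin{equation}\label{eq:eta}
\int_{B_2}\big(1-\eta_j+|\nabla\eta_j|\big)+\int_{B_2\cap\{\eta_j>0\}}\mathcal E_j^2\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:key2} with a fixed cutoff, $\int_{B_4\cap\{|t|<1\}}|\nabla t|^2\le C$. Apply \eqref{eq:div} to $\psi=\zeta\max(-1,\min(t,1))$, where $\zeta$ is a cutoff between $B_3$ and $B_4$. Since $t\psi\ge\zeta(|t|-1)$, we obtain $\int_{B_3}|t|\le C$.

Now let $\zeta$ be a cutoff between $B_2$ and $B_3$, let $1\le\lambda\le1/(2\eps)$, and take $\chi=\lambda\zeta$ in \eqref{eq:key}. The function
\[
G(b,t)=\int_0^t\frac{2(b^2-s^2)_+}{1-\eps^2s^2}\,ds,\qquad 0\le b\le\lambda,
\]
satisfies $|G|\le C\lambda^3$ and $|\partial_bG|\le C\lambda^2$. By \eqref{eq:div} with $\psi=G(\chi,t)$, the term of \eqref{eq:key} which contains $Ut$ equals $\int(tG-\partial_bG\,U\chi)\le C\lambda^3$. Therefore
\begin{equation}\label{eq:cubic}
\int_{B_2\cap\{|t|<\lambda\}}|\nabla t|^2\le C\lambda^3 .
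\end{equation}
The number of powers of $2$ in $[\eps_j^{-1/8},\eps_j^{-1/4}]$ tends to infinity. So we can choose one of them, $\lambda_j$, in such a way that $I_j=\int_{B_2\cap\{\lambda_j<|t|<2\lambda_j\}}|t|\to0$. Put $\eta_j=\min\big(1,(2-|t|/\lambda_j)_+\big)$. Then
\[
\int_{B_2}|\nabla\eta_j|\le\frac1{\lambda_j}\,(C\lambda_j^3)^{1/2}\Big(\frac{I_j}{\lambda_j}\Big)^{1/2}\to0,
\qquad\int_{B_2}(1-\eta_j)\le\frac C{\lambda_j}\to0 .
\]
By \eqref{eq:cubic}, the last integral in \eqref{eq:eta} is at most $C(\|h_j\|_\infty^2+\eps_j^2\lambda_j^4)$, which tends to $0$.
\end{proof}

We record two consequences. If $\phi\in C_c(B_2\times S^1)$, then \eqref{eq:resh} and \eqref{eq:eta} give
\begin{equation}\label{eq:conv}
\int\eta_j\,\phi\to\int\phi\,d\m .
\end{equation}
If $\psi_j$ are uniformly bounded, compactly supported in $B_2$ and Lipschitz on $\spt\eta_j$, then \eqref{eq:div} and \eqref{eq:eta} give
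\begin{equation}\label{eq:transport}
\int\eta_j\,(U\psi_j-t\psi_j)\to0 .
\end{equation}

\subsection{Length of the rulings}

We can now pass to the limit.

\begin{proof}[Proof of Theorem \ref{thm:rulings}]
The first claim follows from $\partial_z\one_{E_j}=-t\mu_j$ and Lemma \ref{lem:cutoff}. For $\phi\in C_c^\infty(B_2\times S^1)$, formulas \eqref{eq:chain}, \eqref{eq:conv} and \eqref{eq:transport} give
\begin{equation}\label{eq:Xm}
\int\X\phi\,d\m=\lim_j\int\eta_j\,t\,\phi .
\end{equation}
The right side is bounded by $C\sup|\phi|$, which is the second claim.

Let $\mathcal K\subset\mathcal O_L$ be compact. We first construct $\chi,S\in C_c^\infty(B_2\times S^1)$ such that
\begin{equation}\label{eq:chiS}
0\le\chi\le1,\qquad\chi=1\text{ on }\mathcal K,\qquad|S|\le L\chi,\qquad\X\chi=0\ \text{ and }\ \X S=\chi\ \text{ on }\spt\m .
\end{equation}
For $L\le c$ orbit arcs of length $2L$ are embedded. So each $y\in\mathcal K$ is the origin of a flow box with coordinates $(s,w)$, $|s|<L$, in which $\X=\partial_s$. The points $(s_\pm,0)$ lie outside the closed set $\spt\m$. Take a bump function of $s$ whose derivative is supported near $s_\pm$, and multiply it by a bump function of $w$ with small support. The product $\chi_y$ equals $1$ near $y$ and satisfies $\X\chi_y=0$ on $\spt\m$. Choose finitely many of these functions, $\chi_1,\chi_2,\dots$, so that the sets $\{\chi_i=1\}$ cover $\mathcal K$, and let $s_i$ be the corresponding coordinates. With $\tilde\chi_i=\chi_i\prod_{k<i}(1-\chi_k)$, the functions $\chi=\sum\tilde\chi_i$ and $S=\sum s_i\tilde\chi_i$ satisfy \eqref{eq:chiS}.

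By \eqref{eq:chain}, \eqref{eq:eta} and \eqref{eq:conv}, $\int_{\{\eta_j>0\}}|\nabla\chi|^2\to0$. Put $m=\int\chi^2d\m$ and fix $\lambda\ge1$. Inequality \eqref{eq:key2} for the function $\lambda\chi$ gives
\begin{equation}\label{eq:D}
D:=\limsup_j\int_{\{|t|<\lambda\chi\}}|\nabla t|^2\le2\Lambda+C\lambda^4m .
\end{equation}
Next apply \eqref{eq:transport} to $\psi_j=\max\big(-\chi^2,\min(\chi^2,\chi t/\lambda)\big)$. We have $t\psi_j\ge\chi^2(|t|-\lambda)$ and
\[
|U\psi_j|\le2|\nabla\chi|+\lambda^{-1}\chi\,|\nabla t|\,\one_{\{|t|<\lambda\chi\}} .
\]
Hence
\[
\limsup_j\int\eta_j\chi^2|t|\le\lambda m+\lambda^{-1}(mD)^{1/2}.
\]
On the other hand, \eqref{eq:Xm} with $\phi=\chi S$ shows that $m$ is at most $L$ times the left side. If $L\lambda\le1/2$ we conclude that
\[
m\le4L^2\lambda^{-2}D\le8\Lambda L^2\lambda^{-2}+CL^2\lambda^2m .
\]
Take $\lambda=c_0/L$, with a universal $c_0$ so small that the last term is at most $m/2$. For $L\le c_0$ this gives $\m(\mathcal K)\le m\le CL^4$.
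\end{proof}

\section{Entire minimizers in the Heisenberg group}\label{sec:entire}

In this section $A=I$. We write $\nabla_0=(Y_1,Y_2)$ and $\pi(x,z)=x$. We describe a point of $\HH\times S^1$ by $(x,z,e)$, with $e=(-\sin\vartheta,\cos\vartheta)$. The flow $\Gamma_s$ fixes $e$ and moves $x$ to $x+se$. For the subgraph of a locally Lipschitz function $f$ we have
\begin{equation}\label{eq:graph}
\nu\,\pi_\#\mu=\big(\tfrac12Jx-Df\big)\,dx .
\end{equation}
For $\rho\in\mathcal R$ put
\[
\tau(x)=\sup\{s\ge0:\ \rho(x+se)=\rho(x)+s\ \text{ for some unit vector }e\}.
\]

\begin{lemma}\label{lem:rho}
If $\rho\in\mathcal R$, then $\tau$ is locally bounded and $0\le a_\rho\le\tau$. The function $f_\rho$ exists and is locally Lipschitz, and $E=\{z<f_\rho\}$ is a minimizer in $\HH$. The set $\partial E\setminus\partial^*E$ has Hausdorff dimension at most $1$.
\end{lemma}

\begin{proof}
Suppose that $\rho(y+se)=\rho(y)+s$ and that $b$ is a supergradient of $\rho$ at $x$. Since $\rho$ is concave and $1$-Lipschitz,
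\begin{equation}\label{eq:tau}
s\,(1-\langle b,e\rangle)\le2|y-x| .
\end{equation}
As $\rho$ is not affine, it has two different supergradients. Applying \eqref{eq:tau} to both shows that $\tau$ is locally bounded. With $y=x$ it shows that $D\rho(y)=e$ whenever $s>0$.

If $e=D\rho(x)$ is a unit vector, concavity and the Lipschitz bound force $\rho(x-se)=\rho(x)-s$ for $s\ge0$. Thus $F_s(x)=x-sD\rho(x)$ satisfies $\tau\circ F_s\ge s$ and $D\rho\circ F_s=D\rho$. By concavity $F_s$ does not decrease distances, so $(F_s)_\#dx\le\one_{\{\tau\ge s\}}dx$. Hence $a_\rho$ is a function and $a_\rho\le\tau$. Furthermore
\[
\int a_\rho\langle D\rho,D\phi\rangle\,dx=-\int\!\!\int_0^\infty\frac d{ds}\phi(F_sx)\,ds\,dx=\int\phi\,dx .
\]
So $\frac12x+a_\rho D\rho$ is locally bounded and divergence free, and $f_\rho$ exists.

By \eqref{eq:graph}, $\pi_\#\mu=a_\rho\,dx$ and $\nu=-JD\rho$. The mollifications in $x$ of $-JD\rho$ are smooth horizontal fields with zero divergence and norm at most $1$. They converge to $\nu$ $\mu$-almost everywhere, so the divergence theorem shows that $E$ is a minimizer.

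The gradient of $\rho$ is continuous on the set where it exists, so the points of $\partial E$ over that set belong to $\partial^*E$. The complement of that set in $\R^2$ is covered by countably many Lipschitz curves. It is also the union of the sets $N_k$ of points with a supergradient of norm at most $1-1/k$. For $x\in N_k$, \eqref{eq:tau} gives $|Df_\rho(y)-\frac12Jy|\le\tau(y)\le2k|y-x|$. Therefore
\[
\big|f_\rho(x')-f_\rho(x)-\tfrac12\langle Jx,x'\rangle\big|\le(2k+1)|x'-x|^2 .
\]
This means that $x\mapsto(x,f_\rho(x))$ is Lipschitz from $N_k$ to $(\HH,d)$, which proves the last claim.
\end{proof}

For the converse, let $E$ be any minimizer in $\HH$. We first show that it has a calibration which does not depend on $z$.

\begin{lemma}\label{lem:calib}
There is a $1$-Lipschitz function $\rho_0$ on $\R^2$ whose mollifications $\rho_k$ satisfy $\langle D\rho_k(x),e\rangle\to1$ in $L^1_{loc}(\m)$.
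\end{lemma}

\begin{proof}
Call $\xi\in L^\infty(\HH;\R^2)$ admissible if $|\xi|\le1$ and $\int\langle\xi,\nabla_0\phi\rangle=0$ for all $\phi\in C_c^\infty$. For a set $F$ of locally finite perimeter define
\[
\Delta_F(\phi)=\int\phi\,dP(F;\cdot)-\int_F\langle\xi,\nabla_0\phi\rangle .
\]
Approximating $\one_F$ by smooth functions we see that $\Delta_F$ is a nonnegative measure.

There is an admissible $\xi$ with $\Delta_E=0$. Indeed, fix a ball $B$ with $\mu(\partial B)=0$, and smooth functions $0\le g_k\le1$ with $g_k\to\one_E$ in $L^1_{loc}$ and $|\nabla_0g_k|\rightharpoonup\mu$. Put
\[
m_k=\inf_{\psi\in C_c^\infty(B)}\int_B|\nabla_0(g_k+\psi)| .
\]
Truncation, compactness, the coarea formula and the minimality of $E$ give $m_k\to\mu(B)$. By the Hahn--Banach theorem there is $\xi_k$, admissible in $B$, with $-\int_B\langle\xi_k,\nabla_0g_k\rangle=m_k$. Thus $|\nabla_0g_k|+\langle\xi_k,\nabla_0g_k\rangle\to0$ in $L^1(B)$. Multiply by a test function and integrate by parts: any weak-$*$ limit of $\xi_k$ has $\Delta_E=0$ in $B$. A second weak-$*$ limit, as $B$ exhausts $\HH$, gives $\xi$.

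For $R>0$ let $\Psi^R_s$ be the flow of the field \eqref{eq:contact} built from $\zeta\circ\delta_{1/R}$, and put $F=\Psi^R_sE$. Formula \eqref{eq:change} holds also for $P$, with the horizontal block of $M_s$. The perimeter is minimal at $s=0$, so for $R=1$ and $|s|\le1$ it increases by at most $Cs^2$. By scaling,
\[
\Delta_F(\HH)=P(F;B_{6R})-P(E;B_{6R})\le Cs^2/R\qquad\text{for }|s|\le R^2 .
\]
Here the equality holds because $\Delta_E=0$ and $F\Delta E\Subset B_{6R}$. On any fixed ball, $F$ coincides for large $R$ with the vertical translate $E_s$ of $E$. Hence $\Delta_{E_s}=0$ for every $s$.

Equivalently, $\Delta_E=0$ for every vertical translate of $\xi$. Average these translates over longer and longer intervals and take a weak-$*$ limit. We obtain an admissible $\xi=\xi(x)$ with $\Delta_E=0$. It is divergence free in $\R^2$, so $J\xi=D\rho_0$ with $\rho_0$ $1$-Lipschitz. Finally, for $\phi\in C_c^\infty(\HH)$,
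\[
\int\phi\,\langle D\rho_k,e\rangle\,d\m=\int_E\langle-JD\rho_k,\nabla_0\phi\rangle\to\int_E\langle\xi,\nabla_0\phi\rangle=\int\phi\,d\mu .
\]
Since $\langle D\rho_k,e\rangle\le1$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:split}
There are measures $\m_\pm\ge0$ with $\m=\m_++\m_-$ such that $(\Gamma_{-s})_\#\m_+\le\m_+$ and $(\Gamma_s)_\#\m_-\le\m_-$ for all $s\ge0$.
\end{lemma}

\begin{proof}
Apply Sections \ref{sec:prel} and \ref{sec:asym} to $\delta_{1/R}E$, with $R\ge1$, and dilate back. Under $\delta_R$ the quantities $\eps$, $t$, $\nabla$ and $\mu_j$ are multiplied by $R$, $R^{-1}$, $R^{-1}$ and $R^3$. So we get surfaces approximating $E$ in $B_{2R}$ for which \eqref{eq:key2} holds with $\Lambda/R$ in place of $\Lambda$. For $R=j$ take a member of this sequence with a sufficiently large index. This gives a diagonal sequence for which \eqref{eq:eta}, \eqref{eq:conv} and \eqref{eq:transport} hold on every ball $B_r$, and for which, when $j$ is large,
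\[
\int_{B_r\cap\{|t|<2\lambda\}}|\nabla t|^2\le C_r\lambda^2\qquad\text{for }j^{-1/2}\le\lambda\le1 .
\]
By the pigeonhole principle on slowly growing balls, there are powers of two $\lambda_j\in[j^{-1/2},j^{-1/4}]$ such that $\mu_j(B_r\cap\{\lambda_j<t<2\lambda_j\})\to0$ for every $r$. Put $\Phi_j=\min\big(1,(t/\lambda_j-1)_+\big)$. The Cauchy--Schwarz inequality gives $\int_{B_r}|\nabla\Phi_j|\to0$.

Let $\m_+$ and $\m_-$ be subsequential limits of the lifts of $\eta_j\Phi_j\mu_j$ and $\eta_j(1-\Phi_j)\mu_j$ to $\HH\times S^1$. For a test function $\phi\ge0$ apply \eqref{eq:transport} to $\Phi_j\phi$ and to $(1-\Phi_j)\phi$. Since $t\Phi_j\ge0$ and $t(1-\Phi_j)\le2\lambda_j$, we get $\pm\int\X\phi\,d\m_\pm\ge0$. Replacing $\phi$ by $\phi\circ\Gamma_s$ and integrating in $s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bernstein}]
The listed sets are minimizers, by Lemma \ref{lem:rho} and because half-spaces have a constant calibration. Conversely let $E$ be a minimizer. By Theorem \ref{thm:known}(c) we may assume that $e$ is not constant on $\spt\m$.

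For $(x,z,e)\in\HH\times S^1$ and $s\geq0$ we have
\[
s-\rho_k(x)+\rho_k(x-se)=\int_0^s\big(1-\langle D\rho_k,e\rangle\big)\circ\Gamma_{-s'}\,ds' .
\]
By Lemmas \ref{lem:calib} and \ref{lem:split} the right side tends to $0$ in $L^1_{loc}(\m_+)$. So $\rho_0(x-se)=\rho_0(x)-s$ on $\spt\m_+$, for all $s\ge0$. Using the Lipschitz bound and letting $s\to\infty$,
\[
\rho_0(y)\le\rho_0(x)+\langle e,y-x\rangle\qquad\text{for all }y\in\R^2,\ (x,z,e)\in\spt\m_+ .
\]
In the same way the opposite inequality holds on $\spt\m_-$. If both measures were nonzero, all these affine functions would have the same slope, which we have excluded. Passing to the complement of $E$ exchanges the two cases, so we may assume $\m=\m_+$.

Let $\rho\ge\rho_0$ be the infimum of these affine functions. It is concave, $|D\rho|=1$ almost everywhere, and $e$ is a supergradient of $\rho$ at $x$ whenever $(x,z,e)\in\spt\m$. Hence $\rho\in\mathcal R$, and $\tau(x-se)\ge s$ on $\spt\m$.

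The formula $\int\phi\,d\mathfrak n=\int\X\phi\,d\m$ defines a nonnegative measure $\mathfrak n$ supported in $\spt\m$. If $\phi$ does not depend on $e$, then
\[
\int\phi\,d\mathfrak n=\int(\nu_1Y_2\phi-\nu_2Y_1\phi)\,d\mu=\int_E\partial_z\phi .
\]
Therefore $\partial_z\one_E\le0$, and $E=\{z<f(x)\}$ for some $f:\R^2\to[-\infty,\infty]$. The projection of $\mathfrak n$ to $\R^2$ is the Lebesgue measure on $\{|f|<\infty\}$. In particular $e=D\rho(x)$ $\mathfrak n$-almost everywhere.

For a test function $\phi$, the function $\psi=\int_0^\infty\phi\circ\Gamma_{-s}\,ds$ is smooth and $\X\psi=\phi$. Its restriction to $\spt\m$ has bounded support, because $\tau$ is locally bounded. Thus $\int\phi\,d\m=\int\psi\,d\mathfrak n$. By monotone convergence we may take $\phi=\phi(x)\ge0$, and we find
\begin{equation}\label{eq:pimu}
\int\phi\;d(\pi_\#\mu)=\int_{\{|f|<\infty\}}\int_0^\infty\phi\big(x-sD\rho(x)\big)\,ds\,dx .
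\end{equation}
So $\pi_\#\mu\le\tau\,dx$. Since $D_x=\nabla_0-\frac12Jx\,\partial_z$, every truncation of $f$ has gradient bounded by $\tau+|x|/2$. As $\mu\ne0$, it follows that $f$ is finite everywhere and locally Lipschitz. Now \eqref{eq:pimu} gives $\pi_\#\mu=a_\rho\,dx$, hence $J\nu=D\rho$ $\mu$-almost everywhere, and \eqref{eq:graph} gives $Df=Df_\rho$.
\end{proof}

\section{Small excess and Lipschitz regularity}\label{sec:reg}

Fix a unit vector $\bar\nu\in\R^2$, and let $\beta\in(-\pi,\pi]$ be the angle from $\bar\nu$ to $\nu^0$. The following is the counterpart of De Giorgi's theorem.

\begin{theorem}\label{thm:eps}
For every $\alpha>0$ there is $\delta>0$ such that, if $E$ is a normalized minimizer with
\[
\int_{B_1}|\nu^0-\bar\nu|^2\,d\mu^0\le\delta,
\]
then $|\beta|\le\alpha$ $\mu^0$-almost everywhere in $B_{1/2}$.
\end{theorem}

We need two lemmas on normalized minimizers. The first says that one steep, almost horizontal chord of $\partial E$ forces a definite amount of steep normals.

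\begin{lemma}\label{lem:cone}
For every $\gamma_0>0$ there are $c',C'>0$ with the following property. Let $\gamma_0\le\gamma\le\pi/4$ and $0<\sigma<1/2$. Let $p,p'\in\partial E\cap B_1$, $p^{-1}p'=(x,z)$ and $0<\ell=|x|\le c'$. Suppose that $|z|\le c'\sigma^2\ell^2$ and that the angle between $x$ and $\bar\nu$ is at most $\pi/2-\gamma-\sigma$. Then
\[
\mu^0\big(\{|\beta|>\gamma\}\cap B(p,C'\ell)\big)\ge c'\sigma^{16}\ell^3 .
\]
\end{lemma}

\begin{proof}
Call $m$ the left side. In this proof constants may depend on $\gamma_0$. The vectors $w_\pm=\sin\gamma\,\bar\nu\pm\cos\gamma\,J\bar\nu$ satisfy $\langle w_\pm,\nu^0\rangle\ge0$ where $|\beta|\le\gamma$. So the derivatives of $\one_E$ along the corresponding left invariant fields have positive parts of mass at most $m$ in $B(p,C'\ell)$. The flows of these fields are right translations, which preserve the volume. Every element $g$ of
\[
\mathcal C=\big\{(s_+w_++s_-w_-,z'):\ s_\pm>0,\ |z'|<\tfrac12s_+s_-\sin2\gamma\big\}
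\]
is a product $(s'w_+,0)(s_-w_-,0)(s''w_+,0)$ with $s',s''>0$ and $s'+s''=s_+$. Following the three flows in turn, and taking $C'$ large, we get
\begin{equation}\label{eq:cone}
\big|\{q\in B(p,\ell)\setminus E:\ qg\in E\}\big|\le C\ell\,m
\end{equation}
for every $g\in\mathcal C$ with $|\pi(g)|\le2\ell$. The set of these $g$ has volume at most $C\ell^4$.

By the assumption on the angle, $x=s_+w_++s_-w_-$ with $s_\pm\ge\ell\sin\sigma/\sin2\gamma$. If $q\in B(p,r)$ and $q'\in B(p',r)$ with $r\le\ell$, then $q^{-1}q'$ differs from $(x,z)$ by at most $2r$ in the first component and by at most $Cr\ell$ in the second. Hence $q^{-1}q'\in\mathcal C$ when $r=c\sigma^2\ell$ and $c,c'$ are small. Integrate \eqref{eq:cone} in $g$ and use Theorem \ref{thm:known}(a):
\[
cr^8\le|B(p,r)\setminus E|\;|B(p',r)\cap E|\le C\ell^5m .\qedhere
\]
\end{proof}

A chord does not detect the orientation of the normal. The second lemma controls reversed normals by means of tilted ones.

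\begin{lemma}\label{lem:reverse}
There is a universal $\kappa\in(0,1/2)$ with the following property. If $p\in B_{1/2}$, $r\le1/10$ and $\mu^0(\{\cos\beta<0\}\cap B(p,2r))\le\kappa r^3$, then
\[
\mu^0\big(\{\cos\beta<0\}\cap B(p,r)\big)\le C\,\mu^0\big(\{|\sin\beta|>\kappa\}\cap B(p,2r)\big).
\]
\end{lemma}

\begin{proof}
For $q\in\partial E\cap B(p,r)$ and $0<s\le r$ put
\[
\zeta_s=s^{-3}\big(1-d(q,\cdot)/s\big)_+,\qquad b(s)=\int\zeta_s\,(\cos\beta)_-\,d\mu^0 .
\]
By Theorem \ref{thm:known}(a), $\int\zeta_s\,d\mu^0\ge c_*$ for a universal $c_*>0$. We claim that, for small $\kappa$, the condition
\begin{equation}\label{eq:max}
\mu^0\big(\{|\sin\beta|>\kappa\}\cap B(q,s)\big)\le\kappa s^3\qquad\text{for all }s\le r
\end{equation}
implies $b(s)<c_*/4$ for all $s\le r$.

Otherwise take counterexamples with $\kappa\to0$, and let $\bar s\le r$ be the largest radius with $b(\bar s)=c_*/4$. Since $b(s)\le\kappa(r/s)^3$, we have $\bar s/r\to0$. Translate $q$ to the origin and dilate by $1/\bar s$. By Theorem \ref{thm:known}(b), a subsequence converges to an entire minimizer for a constant matrix. It has the origin on its boundary, its normal is $\pm\bar\nu$ almost everywhere, and
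\[
b(1)=c_*/4,\qquad b(s)\le c_*/4\quad\text{for }s\ge1 .
\]
It is not a vertical half-space, for which $b=0$ or $b\ge c_*$. So, after an automorphism $(x,z)\mapsto(Bx,z)$, its boundary is one of the graphs of Theorem \ref{thm:bernstein}, and $D\rho$ takes only two values $\pm e$ where $a_\rho>0$. By \eqref{eq:af} and the identity $D\rho\circ F_s=D\rho$, the same holds almost everywhere. Thus $\rho=-|\langle e,x\rangle-l|$ up to a constant, for some $l\in\R$. Then $a_\rho=|\langle e,x\rangle-l|$, and $f_\rho$ is a quadratic polynomial.

Under $\delta_{1/s}$, as $s\to\infty$, the boundary therefore converges to the graph of a quadratic form. This graph is invariant under $x\mapsto-x$, and that symmetry reverses the horizontal normal. Hence $\lim_{s\to\infty}b(s)\ge c_*/2$, a contradiction. The claim is proved.

At a Lebesgue point $q$ of $\nu^0$ with $\cos\beta(q)<0$ and $|\sin\beta(q)|\le\kappa$ we have $\liminf_{s\to0}b(s)\ge c_*/2$. So \eqref{eq:max} fails on some ball centered at $q$. The lemma now follows from Vitali's covering lemma and the upper bound in Theorem \ref{thm:known}(a).
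\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
We may assume $\alpha\le\kappa$. Put $\gamma_0=\alpha/2$ and let $c',C'$ be given by Lemma \ref{lem:cone}. Define
\[
r_{k+1}=\frac{r_k}{2C'+4},\qquad\sigma_k=r_k^{1/40},\qquad\gamma_{k+1}=\gamma_k+2\sigma_k .
\]
The initial radius $r_0$ will be small, depending only on $\alpha$; in particular $\gamma_k\le\alpha$ for all $k$. Fix $p\in\partial E\cap B_{1/2}$. We prove by induction that
\begin{equation}\label{eq:ind}
\mu^0\big(\{|\beta|>\gamma_k\}\cap B(p,r_k)\big)\le r_k^{7/2}.
\end{equation}
Once $r_0$ is fixed, the case $k=0$ holds if $\delta$ is small.

Assume \eqref{eq:ind} and put $L=r_{k+1}$. Let $q\in B(p,2L)$ be a point with $(q,\vartheta(q))\in\spt\m$ and $|\sin\beta(q)|>\sin\gamma_{k+1}$. We claim that $(q,\vartheta(q))\in\mathcal O_L$.

If not, $q$ is an endpoint of an arc of length $L$ of a straight curve contained in $\partial E$. The projection of this arc to $\R^2$ has bounded curvature and is tangent to $J\nu^0(q)$. One of the vectors $\pm J\nu^0(q)$ makes an angle less than $\pi/2-\gamma_{k+1}$ with $\bar\nu$. So the endpoints $p_1,p_2$ of the arc, taken in a suitable order, satisfy $p_1^{-1}p_2=(x,z)$, where $L/2\le|x|\le2L$ and the angle between $x$ and $\bar\nu$ is at most $\pi/2-\gamma_{k+1}+CL$. Since the arc is horizontal, $z$ is the signed area between its projection and the chord, so $|z|\le CL^3$. For small $r_0$, Lemma \ref{lem:cone} applies with $\gamma_k$ and $\sigma_k$, and $B(p_1,C'|x|)\subset B(p,r_k)$. It gives
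\[
r_k^{7/2}\ge c'\,r_k^{2/5}\,(L/2)^3,
\]
which is false for small $r_0$. This proves the claim.

By Theorem \ref{thm:rulings},
\[
\mu^0\big(\{|\sin\beta|>\sin\gamma_{k+1}\}\cap B(p,2L)\big)\le CL^4 .
\]
By \eqref{eq:ind}, the hypothesis of Lemma \ref{lem:reverse} holds with $r=L$. Since $\sin\gamma_{k+1}\le\kappa$, that lemma gives $\mu^0(\{\cos\beta<0\}\cap B(p,L))\le CL^4$. Adding the two estimates,
\[
\mu^0\big(\{|\beta|>\gamma_{k+1}\}\cap B(p,L)\big)\le CL^4\le L^{7/2}.
\]
This completes the induction.

By \eqref{eq:ind} and Theorem \ref{thm:known}(a), the set $\{|\beta|>\alpha\}$ has density zero at every point of $\partial E\cap B_{1/2}$. The measure $\mu^0$ is doubling on $\partial E$, so this set is $\mu^0$-null in $B_{1/2}$.
\end{proof}

We are ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $E$ is normalized, and work in $B_{1/2}$. Statement (iii) follows from the first claim of Theorem \ref{thm:rulings}, since $Y_1,Y_2,\partial_z$ form a frame.

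For $\alpha>0$ let $S_\alpha$ be the set of points of $\partial E$ which have no neighborhood where $\nu^0$ is almost everywhere within an angle $\alpha$ of a constant vector. It is closed. At a point $p\in\partial^*E$ we have $r^{-3}\int_{B(p,r)}|\nu^0-\nu^0(p)|^2d\mu^0\to0$. Theorem \ref{thm:eps}, after rescaling, gives
\begin{equation}\label{eq:cont}
\operatorname*{ess\,sup}_{B(p,r)}|\nu^0-\nu^0(p)|\to0\qquad\text{as }r\to0 .
\end{equation}
So the normal is continuous on $\partial^*E$. A point of $\partial E$ which lies in no $S_\alpha$ is clearly in $\partial^*E$, hence $\partial E\setminus\partial^*E=\bigcup_kS_{1/k}$. By Theorem \ref{thm:known}(d), $\partial E$ is locally an intrinsic Lipschitz graph outside $S_{\pi/4}$. Thus (i) and (ii) follow once we show that each $S_\alpha$ has dimension at most $1$.

We use Federer's argument \cite{Fe}. Suppose that $\mathcal H^s(S_\alpha)>0$ for some $s>1$. Then at some point $p\in S_\alpha$ the set $S_\alpha$ has positive upper density for the Hausdorff content $\mathcal H^s_\infty$. Blow up at $p$ along a sequence of radii which realizes this density. Along a subsequence, the rescaled sets $E_k$ converge to an entire minimizer $E_\infty$ for a constant matrix. The rescaled sets $S_\alpha$, intersected with $\overline{B_1}$, converge in the Hausdorff distance to a compact set $S_\infty\subset\partial E_\infty$ with $\mathcal H^s_\infty(S_\infty)>0$.

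By Theorem \ref{thm:bernstein} and Lemma \ref{lem:rho}, $S_\infty$ contains a point $q\in\partial^*E_\infty$. By Theorem \ref{thm:known}(b), for large $k$ the sets $E_k$ satisfy the rescaled hypothesis of Theorem \ref{thm:eps} in a fixed small ball centered at $q$. Then the rescaled sets $S_\alpha$ avoid a fixed neighborhood of $q$. This contradicts $q\in S_\infty$.

It remains to prove (iv). Let $L\to0$ in Theorem \ref{thm:rulings}: $\m$-almost every point belongs to a nontrivial orbit arc of $\X$ contained in $\spt\m$. Since $\X\m$ is a measure, in a flow box the conditional measures of $\m$ on the orbits are $BV$ functions, and so they have no atoms. On each orbit the maximal nontrivial arcs have countably many endpoints. Hence almost every point is interior to its arc. The projection of the arc is a straight curve contained in $\partial E$. By \eqref{eq:cont}, the only point of $\spt\m$ over $p\in\partial^*E$ is $(p,\vartheta(p))$, so at such a point the curve is orthogonal to $\nu$.
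\end{proof}

\begin{remark}
In $\se$ the straight curves project to arcs of circles, to segments or to points of the plane. Theorem \ref{thm:main} therefore shows that the ruling by such curves, predicted in \cite{CS}, holds almost everywhere on every minimizer. At the points of the exceptional set in (i), Theorem \ref{thm:bernstein} describes all the blow-ups. We do not prove that the boundary is a topological surface at those points.
\end{remark}

\end{document}
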